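# Conder's conjecture and the finite simple quotients of the modular group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\Omega_{2m}^{\pm}(q)$ is generated by an involution and an element of order 3 for every $m\ge5$ and every prime power $q$. This completes the determination of the finite simple quotients of $\mathrm{PSL}_2(\mathbb Z)$. It also proves Conder's conjecture that every non-abelian finite simple group other than $\mathrm{PSU}_3(3)$ is $(2,3)$- or $(2,5)$-generated. We construct, in every characteristic, absolutely irreducible orthogonal $(2,3)$-pairs whose product has a prescribed characteristic polynomial.

## 1. Introduction

A group is *$(2,r)$-generated* if it is generated by an involution and an element of order $r$. A non-abelian simple group is $(2,3)$-generated exactly when it is a quotient of $\mathrm{PSL}_2(\mathbb Z)$.

In 2015 Conder conjectured that every non-abelian finite simple group is $(2,3)$- or $(2,5)$-generated, except $\mathrm{PSU}_3(3)$, which is $(2,7)$-generated. See [2, Conjecture 2.9].

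### Previous results

King [5] proved that every non-abelian finite simple group is $(2,r)$-generated for some prime $r$. The prime in his proof grows with the rank.

The $(2,3)$-generation problem was solved for alternating groups by Miller [9], for sporadic groups by Woldar [18], and for exceptional groups by Lübeck and Malle [7]. Liebeck and Shalev [6] proved that the simple classical groups are $(2,3)$-generated, apart from $\mathrm{PSp}_4(2^j)$, $\mathrm{PSp}_4(3^j)$ and an undetermined finite set.

Building on work of many authors, Pellegrini and Tamburini Bellani determined the exceptions among the linear, unitary and symplectic groups [11, 12, 13], and among the orthogonal groups of dimension at most 8 [10, 14]. In [15] they treated, for odd $q$, the remaining odd-dimensional orthogonal groups, together with

- $\Omega^+_{4j}(q)$ for $j\ge3$, and
- $\Omega^\pm_{4j+2}(q)$ for $j\ge4$ and $q\equiv\pm1\pmod 4$ respectively.

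All other groups $\mathrm P\Omega_{2m}^\pm(q)$ with $m\ge5$ are listed as open in [15]. They include all those with $q$ even, all those of dimension 10 or 14, and all $\mathrm P\Omega^-_{4j}(q)$.

### New results

**Theorem A.** *For every $m\ge5$ and every prime power $q$, the groups $\Omega_{2m}^+(q)$ and $\Omega_{2m}^-(q)$ are $(2,3)$-generated.*

**Theorem B.** *A non-abelian finite simple group is $(2,3)$-generated if and only if it is not isomorphic to one of the following:*

- ${}^2B_2(2^{2j+1})$ $(j\ge1)$, $\mathrm{PSp}_4(2^j)$ $(j\ge2)$, $\mathrm{PSp}_4(3^j)$ $(j\ge1)$;
- $A_6,\ A_7,\ A_8,\ M_{11},\ M_{22},\ M_{23},\ McL$;
- $\mathrm{PSL}_3(4),\ \mathrm{PSU}_3(3),\ \mathrm{PSU}_3(5),\ \mathrm{PSU}_4(3),\ \mathrm{PSU}_5(2),\ \mathrm P\Omega_8^+(2),\ \mathrm P\Omega_8^+(3)$.

**Theorem C.** *Conder's conjecture is true.*

Malle, Saxl and Weigel [8] showed that $\mathrm{PSU}_3(3)$ is the only non-abelian finite simple group not generated by three involutions. Vsemirnov and Nuzhin [17] solved the corresponding problem for conjugate involutions, assuming the conjectured classification of $(2,3)$-generated simple groups. Theorem B makes their result unconditional.

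**Corollary D.** *The only non-abelian finite simple groups not generated by three conjugate involutions are $\mathrm{PSU}_3(3)$ and $A_8$.*

### Method

Our method resembles that of [14]: we fix a permutation matrix $y$ of order 3, let the involution $x$ depend on parameters, and exclude maximal subgroups using eigenspaces and the characteristic polynomial of $xy$. In [14] there are one or two parameters. Here the quadratic form varies together with $x$, which gives enough parameters to *prescribe* the characteristic polynomial. We can then choose $xy$ to have very few maximal overgroups.

The parametrization in Section 2 is modelled on Wall's description of isometries by bilinear forms. Prescribing a characteristic polynomial by a triangular system is in the spirit of Steinberg's cross-section. Choosing $xy$ of order divisible by a primitive prime divisor is a familiar device for the linear groups (compare [11]).

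Our arguments need no computer. Some of the results we cite depend on the classification of finite simple groups and on computations in small groups.

**Notation.** Throughout, $k=\mathbb F_q$ and $\phi=t^2+t+1$. A monic polynomial $f\in k[t]$ is *admissible* if it is a product of distinct irreducible palindromic polynomials of even degree, none equal to $\phi$. Such an $f$ is coprime to $(t^3-1)(t+1)$.

## 2. Orthogonal pairs from cubic matrix polynomials

**Lemma 2.1.** *Let $S,N$ be $a\times a$ matrices over $k$, with $S$ symmetric and invertible, and put*
$$P(t)=St^3+Nt^2+N^{\mathsf T}t+S .$$
*Suppose that $\det P=(\det S)\,\phi^cf$ with $f$ admissible, and that the kernel of $P$ on $(k[t]/\phi)^a$ has $k$-dimension at least $2c$.*

*Then there is a quadratic space $(V,Q)$ with non-degenerate polar form $B$, containing $E=k^a$ as a subspace, and there are $x,y\in \mathrm O(V)$ such that:*

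1. *$x^2=y^3=1$, and $xy$ has characteristic polynomial $f$;*
2. *$(1-x)V=E$, and $e^{\mathsf T}S\,(1-x)v=B(e,v)$ for all $e\in E$ and $v\in V$;*
3. *$(1-x)y$ and $(1-x)y^2$ act on $E$ as $S^{-1}N$ and $S^{-1}N^{\mathsf T}$ respectively.*

*Proof.* Let $\tilde V=E^3$, with $E$ identified with the first summand. Define
$$Q(v_0,v_1,v_2)=\sum_{i\in\mathbb Z/3}\big(v_i^{\mathsf T}Sv_i+v_i^{\mathsf T}Nv_{i+1}\big),$$
$$y(v_0,v_1,v_2)=(v_2,v_0,v_1),\qquad x(v_0,v_1,v_2)=(-v_0-d,\;v_1,\;v_2),$$
where $d=S^{-1}(Nv_1+N^{\mathsf T}v_2)$. Clearly $x^2=y^3=1$, and $y$ preserves $Q$. The terms of $Q$ involving $v_0$ add up to $v_0^{\mathsf T}S(v_0+d)$. Since $S$ is symmetric, $x$ also preserves $Q$.

The polar form of $Q$ is
$$B(v',v)=\sum_i v_i'^{\mathsf T}\big(2Sv_i+Nv_{i+1}+N^{\mathsf T}v_{i-1}\big).$$
Since $(1-x)v=(2v_0+d,0,0)$, the identity in (2) and statement (3) hold on $\tilde V$. The element $g=xy$ is the block companion matrix
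$$g(v_0,v_1,v_2)=(-S^{-1}Nv_0-S^{-1}N^{\mathsf T}v_1-v_2,\;v_0,\;v_1).$$
Its characteristic polynomial is therefore $\det P/\det S=\phi^cf$.

Let $R$ be the radical of $B$. The formula for $B$ says that $R=\ker P(y)$, where matrices act on each summand of $\tilde V$. The subspace $U=\{v:v_0+v_1+v_2=0\}$ is a copy of $(k[t]/\phi)^a$, with $t$ acting as $y$. Hence $\dim(R\cap U)\ge2c$.

By the identity in (2), $x$ is trivial on $R$, so $g^3=1$ on $R$. Thus the characteristic polynomial of $g|_R$ is coprime to $f$, and so divides $\phi^c$. It follows that it equals $\phi^c$, and that $R\subseteq U$.

For $v\in R$ we have $2Q(v)=B(v,v)=0$ and $3Q(v)=Q(v+yv+y^2v)=0$. So $Q$ vanishes on $R$. Therefore $Q,x,y$ descend to $V=\tilde V/R$, and (1) holds.

Since $E\cap U=0$, the space $E$ embeds in $V$. Clearly $(1-x)V\subseteq E$. If $e\in E$ is $S$-orthogonal to $(1-x)V$, then $B(e,V)=0$, so $e=0$. Hence $(1-x)V=E$. ∎

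## 3. Prescribing the determinant

Let $f$ be admissible of degree $2m\ge10$. Write
$$m=3b-c,\qquad c\in\{0,1,2\}.$$
Then $b\ge2$, and $b=2$ exactly when $m\in\{5,6\}$. We construct matrices of size $a=2b$ satisfying the hypotheses of Lemma 2.1.

Work in $k[s^{\pm1}]$ with the involution $\bar s=s^{-1}$. Put
$$t=s^2,\qquad z=s+s^{-1},\qquad u=z^2=t+2+t^{-1}.$$
Then $\phi=t(u-1)$, and $f=t^mF(u)$ with $F$ monic of degree $m$. Also $F(0)=\pm f(-1)\ne0$. Define
$$D(u)=(1-u)^c\,F(u)/F(0).$$
This polynomial has degree $3b$ and satisfies $D(0)=1$.

### 3.1. Parameters

For $\sigma\in k$ let $R_\sigma=k[t^{\pm1}]/(u-\sigma)$. This algebra has basis $1,t^{-1}$ and inherits the involution. A *parameter triple* consists of $\rho,\sigma\in k$ and $\nu\in R_\sigma$ such that
$$\sigma\ne0,\qquad \sigma\ne\rho,\qquad \nu\bar\nu=D(\sigma).$$
When $c=2$ we also require $\sigma=1$ and $\nu=0$.

If $\sigma\notin\{0,4\}$, then $R_\sigma$ is $\mathbb F_{q^2}$ or $k\times k$, and the involution is its non-trivial $k$-automorphism. Every element of $k$ is then a norm, so a suitable $\nu$ exists.

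Parameter triples therefore always exist. For $c\le1$ take $\rho=0$ and any $\sigma\in k\setminus\{0,4\}$; this set is non-empty for every $q$. For $c=2$ take $(\rho,\sigma,\nu)=(0,1,0)$.

Fix a parameter triple, and put
$$\lambda=z(u-\rho),\qquad \delta=z(u-\sigma)=\lambda+(\rho-\sigma)z,\qquad w=\lambda/s\in k[t^{\pm1}].$$
Since $w\bar w=\lambda^2=u(u-\rho)^2$, the element $w$ is a unit in $R_\sigma$. So there are unique $\ell_1,\ell_2\in k$ with
$$1+(\ell_1+\ell_2t^{-1})w=\nu\quad\text{in }R_\sigma .$$
Put $\ell=\ell_1s+\ell_2s^{-1}$ and $\alpha=s+\ell w$. Using $s^3+s^{-3}=z(u-3)$, we find
$$\alpha\bar\alpha=1+u(u-\rho)\big(\ell_1+\ell_2(u-3)+(u-\rho)\ell\bar\ell\,\big).\tag{3.1}$$
This is a polynomial in $u$ of degree at most 4. It agrees with $D$ at $u=0$ and at $u=\sigma$. Hence
$$\alpha\bar\alpha-D=u(u-\sigma)h,\qquad h\in k[u],\quad \deg h=3b-2.\tag{3.2}$$

Define monic polynomials $\psi_j\in k[u]$ of degree $j$ by
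$$\psi_{3i}=\lambda^{2i},\qquad \psi_{3i+1}=\lambda^{2i}(u-\rho),\qquad \psi_{3i+2}=\lambda^{2i}(u-\rho)(u-2).$$
Let $\eta=1$ if $b\ge3$, and $\eta=0$ if $b=2$. There are unique $\kappa_j\in k$ with
$$h=\eta\,\lambda^2(u-3)+\sum_{j=0}^{3b-2}\kappa_j\psi_j.\tag{3.3}$$

### 3.2. The matrix

Let $Z=\bar Z^{\mathsf T}$ be the $b\times b$ matrix, indexed by $0,\dots,b-1$, with
$$Z_{ii}=\kappa_{3i}z+\kappa_{3i+1}\lambda,\qquad Z_{i,i+1}=\kappa_{3i+2}\,s^{-1},\qquad Z_{02}=s^{-1}\ \text{ if }b\ge3,$$
and all other entries above the diagonal zero. Put $\mathbf w=(1,w,\dots,w^{b-1})^{\mathsf T}$. Since $s^2+s^{-2}=u-2$, equation (3.3) says precisely that
$$\bar{\mathbf w}^{\mathsf T}Z\,\mathbf w=zh .$$

Let $A$ be the $(b-1)\times b$ matrix whose row $i$, for $1\le i\le b-1$, has $-\lambda$ in column $i-1$, has $s$ in column $i$, and is zero elsewhere. Let $\mathbf r=(s,\ell,0,\dots,0)$. Then $A\mathbf w=0$ and $\mathbf r\mathbf w=\alpha$. Define
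$$\mathcal P=\begin{pmatrix}Z&\bar A^{\mathsf T}&\bar{\mathbf r}^{\mathsf T}\\ A&0&0\\ \mathbf r&0&\delta\end{pmatrix}.$$
We denote the corresponding basis of $E=k^{2b}$ by
$$e_0,\dots,e_{b-1};\qquad e'_1,\dots,e'_{b-1};\qquad e_* .$$

We have $\bar{\mathcal P}^{\mathsf T}=\mathcal P$, and every entry is a $k$-linear combination of $\lambda,s,s^{-1}$. So there are unique matrices $S=S^{\mathsf T}$ and $M$ over $k$ with
$$\mathcal P=\lambda S+sM+s^{-1}M^{\mathsf T}.\tag{3.4}$$
Put $N=M+(3-\rho)S$. Since $\lambda=s^3+s^{-3}+(3-\rho)z$, we have
$$s^3\mathcal P=St^3+Nt^2+N^{\mathsf T}t+S=P(t).$$

**Lemma 3.1.** *The matrices $S,N$ satisfy the hypotheses of Lemma 2.1.*

*Proof.* Apply to $\mathcal P$ the Hermitian congruence that replaces $e_0$ by $\sum_i w^ie_i$. It has determinant 1. Order the basis as $(e_0,e_*)$, $(e_1,\dots,e_{b-1})$, $(e'_1,\dots,e'_{b-1})$. The result is
$$\begin{pmatrix}\Delta&*&0\\ *&*&\bar A_1^{\mathsf T}\\ 0&A_1&0\end{pmatrix},\qquad \Delta=\begin{pmatrix}zh&\bar\alpha\\ \alpha&\delta\end{pmatrix},$$
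where $A_1$ is triangular with every diagonal entry equal to $s$. The last block row and column can be used to clear the starred blocks without changing $\Delta$.

All entries lie in $s\,k[t^{\pm1}]$, so all these operations have coefficients in $k[t^{\pm1}]$. Thus $P$ is equivalent over $k[t^{\pm1}]$ to $I_{2b-2}\oplus s^{-1}\Delta$. Moreover, by (3.2),
$$\det\mathcal P=(-1)^{b-1}\big(u(u-\sigma)h-\alpha\bar\alpha\big)=(-1)^bD .$$
So $\det P=(-t)^{3b}D$ is a non-zero scalar multiple of $\phi^cf$. It has degree $6b$, and its coefficient of $t^{6b}$ is $\det S$. Hence $S$ is invertible and $\det P=(\det S)\phi^cf$.

It remains to bound the kernel modulo $\phi$. For $c=0$ there is nothing to prove.

For $c=1$, let $d_i$ be the invariant factors of $P$ over $k[t]$. The kernel has dimension $\sum_i\deg\gcd(d_i,\phi)$. This is at least 2, because $\phi$ divides $\prod_i d_i$.

For $c=2$ we have $\sigma=1$ and $\nu=0$, so $u-1$ divides $\alpha$, $\bar\alpha$ and $\delta$. Then $(u-1)^2$ divides $\alpha\bar\alpha-D$, so $u-1$ divides $h$ by (3.2). Hence $\Delta\equiv0\pmod\phi$, and the kernel has dimension 4. ∎

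From now on, $V,x,y$ are the objects given by Lemma 2.1 for these matrices. We put $g=xy$ and $H=\langle x,y\rangle$.

## 4. Absolute irreducibility

Put $T=S^{-1}M$ and $T'=S^{-1}M^{\mathsf T}$. These differ from $S^{-1}N$ and $S^{-1}N^{\mathsf T}$ by a scalar matrix. Lemma 2.1(2) and (3) therefore give:

> **(∗)** Every endomorphism of $V$ commuting with $H$ preserves $E$ and commutes there with $T$ and $T'$.

We also use the Dickson invariant. On the orthogonal group of a non-degenerate quadratic space, the map $\gamma\mapsto\operatorname{rank}(1-\gamma)\bmod2$ is a homomorphism, in every characteristic [16, Chapter 11].

Write $D^\flat=(D-1)/u\in k[u]$.

**Proposition 4.1.** *The group $H$ is absolutely irreducible on $V$ if any one of the following holds:*

- (a) $b\ge3$;
- (b) $D^\flat(\rho)\ne0$;
- (c) $\kappa_2(\rho-\sigma)\ne\ell_2$.

*Proof.* Let $W=\langle e'_1,\dots,e'_{b-1}\rangle$.

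*Step 1: $\ker T=W$.* We read off $M$ from (3.4). Its columns $e'_i$ are zero. Its row $e'_i$ has a single non-zero entry, in column $e_i$. So it suffices to show that the columns $e_0$ and $e_*$ are linearly independent. They have the following entries, where row $e_2$ is present only if $b\ge3$.

| | row $e_0$ | row $e_1$ | row $e_2$ | row $e_*$ |
|---|---|---|---|---|
| column $e_0$ | $\kappa_0$ | $\kappa_2$ | $1$ | $1$ |
| column $e_*$ | $0$ | $\ell_2$ | $0$ | $\rho-\sigma$ |

Since $\rho\ne\sigma$, the columns are independent in cases (a) and (c), and also whenever $\kappa_0\ne0$. By (3.3), $\kappa_0=h(\rho)$. Divide (3.2) by $u$, use (3.1), and put $u=\rho$. This gives $(\rho-\sigma)\kappa_0=-D^\flat(\rho)$, which settles case (b).

*Step 2: the action of $T'$ on $W$.* By (3.4), $Se'_i=-e_{i-1}$ and $M^{\mathsf T}e'_i=e_i$. Put $W'=W+T'W$. Then
$$SW'=\langle e_0,\dots,e_{b-1}\rangle,\qquad \dim W'/W=1.\tag{4.1}$$
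Also $T'e'_i=-e'_{i+1}$ for $i<b-1$, while $T'e'_{b-1}\notin W$. So $W$ contains no non-zero $T'$-invariant subspace.

*Step 3: $H$ is irreducible.* Since $f$ is admissible, the primary components of $g$ are irreducible $k[g]$-modules and are mutually orthogonal. Every $g$-invariant subspace is a sum of some of them, and so is non-degenerate. It therefore suffices to show that in any $H$-invariant decomposition $V=V_1\perp V_2$ one summand is zero.

We have $E=E_1\oplus E_2$ with $E_i=(1-x)V_i$. By Lemma 2.1(2), this sum is $S$-orthogonal. Apply (∗) to the two projections, and put $W_i=W\cap E_i$. By Step 1,
$$W=W_1\oplus W_2,\qquad W'=(W_1+T'W_1)\oplus(W_2+T'W_2).$$
As $\dim W'/W=1$, one of the $W_i$, say $W_2$, is $T'$-invariant. By Step 2, $W_2=0$. Hence $W'\subseteq E_1$.

So $E_2$ is $S$-orthogonal to $W'$, and (4.1) gives $E_2\subseteq W\oplus ke_*$. Since $E_2\cap W=0$, we get $\dim E_2\le1$.

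On $V_2$, the element $y$ has Dickson invariant 0 because $y^3=1$. So does $g$, because $1-g$ is invertible and $\dim V_2$ is even. Hence $x$ has Dickson invariant 0 on $V_2$, which means that $\dim E_2$ is even. Thus $E_2=0$. Then $g^3=y^3=1$ on $V_2$. Since $f$ is coprime to $t^3-1$, we conclude that $V_2=0$.

*Step 4: absolute irreducibility.* By Step 3, $K=\operatorname{End}_{kH}(V)$ is a finite field. By (∗) and Step 1, both $W$ and $W'$ are $K$-subspaces. Since $\dim_kW'/W=1$, we have $K=k$. ∎

In particular, every admissible polynomial of degree at least 14 is the characteristic polynomial of $xy$ for an absolutely irreducible orthogonal pair with $x^2=y^3=1$.

## 5. The choice of $f$

Let $\zeta$ have degree $2d$ over $k$ and satisfy $\zeta^{q^d+1}=1$. Its minimal polynomial $f_\zeta$ is palindromic. We have $f_\zeta=t^dF_\zeta(u)$, where $F_\zeta$ is the minimal polynomial of $\theta=\zeta+2+\zeta^{-1}\in\mathbb F_{q^d}$.

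**Lemma 5.1.**

1. *If $q$ is odd, then $f_\zeta(-1)$ is a square in $k$ if and only if $\zeta^{(q^d+1)/2}=1$.*
2. *If $q$ is odd, then $F_\zeta(4)/F_\zeta(0)$ is a non-square in $k$.*
3. *If $q$ is even, then $F_\zeta'(0)\ne0$.*

*Proof.* For odd $q$, an element of $\mathbb F_{q^d}^*$ is a square if and only if its norm to $k$ is a square.

(1) The value $f_\zeta(-1)$ is the norm of $\theta=(1+\zeta)^{q^d+1}$. Since $(1+\zeta)^{q^d-1}=\zeta^{-1}$, we have $\theta^{(q^d-1)/2}=\zeta^{-(q^d+1)/2}$.

(2) The polynomial $t^2+(2-\theta)t+1$ is irreducible over $\mathbb F_{q^d}$, so its discriminant $\theta(\theta-4)$ is a non-square. The stated quotient is the norm of $(\theta-4)/\theta$.

(3) The irreducibility of $t^2+\theta t+1$ means that $\theta^{-1}$ has absolute trace 1. Hence $F'_\zeta(0)/F_\zeta(0)=\operatorname{Tr}_{\mathbb F_{q^d}/k}(\theta^{-1})\ne0$. ∎

We choose $f$ according to the target group.

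| Target | $f$ | Orders of the roots |
|---|---|---|
| $\Omega^-_{2m}(q)$ | $f_\zeta$ | $\lvert\zeta\rvert=(q^m+1)/\gcd(2,q-1)$ |
| $\Omega^+_{2m}(q)$, $q\ge3$ | $f_\zeta f_\xi$ | $\lvert\zeta\rvert=q^{m-1}+1$, $\ \lvert\xi\rvert=q+1$ |
| $\Omega^+_{2m}(2)$ | $f_\zeta f_\xi$ | $\lvert\zeta\rvert=2^{m-2}+1$, $\ \lvert\xi\rvert=5$ |

The factors have degrees $2m$, $(2m-2,\,2)$ and $(2m-4,\,4)$ respectively. All roots have order greater than 3, so $f$ is admissible.

**Proposition 5.2.** *For each target with $m\ge5$, one can choose $f$ as in the table, and a parameter triple, so that $H$ is absolutely irreducible.*

*Proof.* For $m\ge7$ apply Proposition 4.1(a). It remains to treat $m=5$, where $c=1$, and $m=6$, where $c=0$. Recall that $\nu$ exists whenever $\sigma\notin\{0,4\}$.

*Case $m=5$, $q\ge3$.* Take $\rho=1$ and $\sigma\in k\setminus\{0,1,4\}$. For $q=3$ this means $\sigma=2$. Since $D(1)=0$, we have $D^\flat(\rho)=-1$, so Proposition 4.1(b) applies.

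*Case $\Omega^-_{12}(q)$.* Take $\rho=4$ and $\sigma\notin\{0,4\}$. For odd $q$, Lemma 5.1(2) gives $D(4)\ne1$. For even $q$ we have $\rho=0$, and $D^\flat(0)=D'(0)\ne0$ by Lemma 5.1(3). So (b) applies in both cases.

*Case $\Omega^+_{12}(q)$, $q\ge3$.* Take $\rho=\xi+2+\xi^{-1}\in k^*$. Then $D(\rho)=0$, so $D^\flat(\rho)\ne0$. For $q\ge4$ take $\sigma\notin\{0,4,\rho\}$. For $q=3$ we have $\rho=2$, and we take $\sigma=1=4$ and $\nu=1$. This is allowed because, by Lemma 5.1(2), $D(4)$ is a product of two non-squares of $\mathbb F_3$ and so equals 1. Again (b) applies.

Three groups over $\mathbb F_2$ remain. For each take $\rho=0$ and $\sigma=1$. Then $u=t+t^{-1}$ and $\psi_j=u^j$.

*Case $\Omega_{10}^+(2)$.* Here $f=(t^6+t^3+1)(t^4+t^3+t^2+t+1)$, and
$$D=(1+u)(1+u+u^3)(1+u+u^2)=1+u+u^4+u^6 .$$
So $D^\flat(0)=1$, and (b) applies.

*Case $\Omega_{12}^+(2)$.* Take $f_\zeta=t^8+t^5+t^4+t^3+1$, whose roots have order 17. Then
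$$D=(1+u+u^4)(1+u+u^2)=1+u^3+u^4+u^5+u^6 .$$
As $D(1)=1$, we may take $\nu=1$. Then $\ell=0$, $\alpha\bar\alpha=1$ and $h=u^2+u^4$. Thus $\kappa_2=1$ and $\ell_2=0$, so (c) applies.

*Case $\Omega_{10}^-(2)$.* Take $f=t^{10}+t^9+t^5+t+1$, whose roots have order 33. Then
$$D=(1+u)(1+u+u^3+u^4+u^5)=1+u^2+u^3+u^6 .$$
We get $\nu=0$, $\ell=s^{-1}$, $\alpha\bar\alpha=1+u^2$ and $h=u^2+u^3+u^4$. In the basis $e_0,e_1,e'_1,e_*$,
$$S=\begin{pmatrix}0&0&1&0\\0&1&0&0\\1&0&0&0\\0&0&0&1\end{pmatrix},\quad
M=\begin{pmatrix}0&0&0&0\\1&1&0&1\\0&1&0&0\\1&0&0&1\end{pmatrix},\quad
T^2=\begin{pmatrix}1&1&0&1\\0&0&0&0\\0&0&0&0\\1&1&0&1\end{pmatrix}.$$
The group $H$ is irreducible because $f$ is. By (∗), the one-dimensional space $T^2E$ is a vector space over the field $\operatorname{End}_{kH}(V)$. So this field is $k$. ∎

## 6. Proof of Theorem A

Let $\Phi_e^*(q)$ be the largest divisor of $q^e-1$ coprime to $q^i-1$ for all $1\le i<e$. Call a subgroup of $\mathrm{GL}(V)$ a *field-extension subgroup* if it normalizes a field $K$ with $k\subsetneq K\subseteq\operatorname{End}_k(V)$. We use two published results, stated here for $m\ge5$ and in the weaker form that we need.

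**(O1)** (Guralnick and Malle [3, Lemmas 2.1, 2.9 and 2.10, with their tables].) *Let either $\Omega=\Omega^-_{2m}(q)$ and $e=2m$, or $\Omega=\Omega^+_{2m}(q)$ with $q\ge3$ and $e=2m-2$. A maximal subgroup of $\Omega$ containing an element of order $\Phi^*_e(q)$ is reducible, or is a field-extension subgroup, or is one of*
$$A_{12}<\Omega_{10}^-(2);\qquad A_{13},\ \mathrm{PSL}_2(13),\ \mathrm{PSL}_3(3)<\Omega^-_{12}(2);\qquad A_{20}<\Omega_{18}^-(2).$$

**(O2)** (Bubboloni, Spiga and Weigel [1, Lemma 8.2], with $q=2$.) *Let $g\in\Omega^+_{2m}(2)$ act irreducibly on the two summands of a decomposition of dimensions $4$ and $2m-4$, with orders $5$ and $2^{m-2}+1$ on them. Then every maximal subgroup containing $g$ is reducible or a field-extension subgroup.*

Fix a target group, and take $V,x,y$ as in Proposition 5.2.

**The form has the required type.** A non-degenerate even-dimensional quadratic space with an irreducible isometry has minus type [4]. So $V$ has minus type when $f$ is irreducible, and plus type when $f$ has two irreducible factors.

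**The group $H$ lies in $\Omega(V)$.** The element $y$ has odd order, so $y\in\Omega(V)$. Since $1-g$ is invertible, $g$ has Dickson invariant 0. For even $q$ this gives $g\in\Omega(V)$.

For odd $q$, Zassenhaus's formula [19] says that the spinor norm of $g$ is
$$\det\big((1+g)/2\big)=2^{-2m}f(-1)$$
modulo squares. By Lemma 5.1(1), $f(-1)$ is a square in the minus case, and is a product of two non-squares in the plus case. So again $g\in\Omega(V)$. Hence $H=\langle g,y\rangle\le\Omega(V)$.

**The element $g^6$ has a simple eigenvalue.** Let $e=\deg f_\zeta$, so that $e>m$. Suppose first that $(q,e)\ne(2,6)$. By Zsigmondy's theorem, $q^e-1$ has a primitive prime divisor. This prime exceeds 3 and divides $|\zeta|$, so $\zeta^6$ has degree $e$ over $k$. Since $2e>\dim V$, it is a simple eigenvalue of $g^6$.

If $(q,e)=(2,6)$, the roots of $f$ have orders 9 and 5. Each primitive fifth root of unity is then a simple eigenvalue of $g^6$.

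**The group $H$ is not a field-extension subgroup.** Suppose that $H$ normalizes a field $K\supsetneq k$, and let $\pi:H\to\operatorname{Gal}(K/k)$ be the resulting homomorphism. It is non-trivial because $H$ is absolutely irreducible. The elements $\pi(x)$ and $\pi(y)$ commute and have orders dividing 2 and 3. Hence $\pi(g)\ne1$ and $\pi(g)^6=1$.

Write $V\otimes_k\bar k=\bigoplus_\tau V_\tau$, where $K$ acts on $V_\tau$ through the $k$-embedding $\tau:K\to\bar k$. Then $g$ permutes the summands and fixes none of them, while $g^6$ preserves each. The actions of $g^6$ on $V_\tau$ and on $gV_\tau$ are conjugate. So $g^6$ has no simple eigenvalue, a contradiction.

**Conclusion.** Suppose that $H$ lies in a maximal subgroup of $\Omega(V)$. By the above, this subgroup is irreducible and is not a field-extension subgroup. For $\Omega^+_{2m}(2)$ this contradicts (O2).

In the other cases $\Phi_e^*(q)$ is an odd divisor of $q^{e/2}+1$. It therefore divides $|g|$, and (O1) applies. For the three exceptional targets in (O1), $g$ has order $33$, $65$ and $513$ respectively. None of the corresponding listed subgroups has an element of that order.

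Hence $H=\Omega(V)$. This group is not cyclic, so $x$ and $y$ have orders exactly 2 and 3. ∎

## 7. Proofs of the consequences

**Proof of Theorem B.** We use the classification of finite simple groups.

- The alternating exceptions are $A_6$, $A_7$ and $A_8$ [9].
- The sporadic exceptions are $M_{11}$, $M_{22}$, $M_{23}$ and $McL$ [18].
- The exceptions of exceptional Lie type are the Suzuki groups [7]. Here we count $G_2(2)'\cong\mathrm{PSU}_3(3)$ as classical.
- The exceptions among linear, unitary and symplectic groups are known by [6, 11, 12, 13]; see the summary in [15, §1]. They are $\mathrm{PSp}_4(2^j)$, $\mathrm{PSp}_4(3^j)$, $\mathrm{PSL}_2(9)\cong A_6$, $\mathrm{PSL}_4(2)\cong A_8$, $\mathrm{PSL}_3(4)$, $\mathrm{PSU}_3(3)$, $\mathrm{PSU}_3(5)$, $\mathrm{PSU}_4(2)\cong\mathrm{PSp}_4(3)$, $\mathrm{PSU}_4(3)$ and $\mathrm{PSU}_5(2)$.
- There are no exceptions among the groups $\Omega_{2j+1}(q)$ with $j\ge3$ and $q$ odd [10, 15].
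- The orthogonal exceptions in dimension 8 are $\mathrm P\Omega_8^+(2)$ and $\mathrm P\Omega_8^+(3)$, found by Vsemirnov; see [14].

Only the groups $\mathrm P\Omega^\pm_{2m}(q)$ with $m\ge5$ remain. They are non-cyclic quotients of the groups in Theorem A, so they are $(2,3)$-generated. ∎

**Proof of Theorem C.** It suffices to consider the groups listed in Theorem B, and for these the result is known. King [5, Lemma 2.4] proves that the two symplectic families are $(2,5)$-generated. The same property is recorded for the Suzuki groups (due to Evans) and for the listed alternating and sporadic groups in [5, §1].

The remaining listed classical groups are $(2,5)$-generated, except for $\mathrm{PSU}_3(3)$, which is $(2,7)$-generated. See [5, Lemma 2.2 and the remark following it] and, for $\mathrm P\Omega_8^+(3)$, [14, §1]. ∎

**Proof of Corollary D.** Suppose that $G=\langle x,y\rangle$ is simple, with $|x|=2$ and $|y|=3$. Then $\langle x,x^y,x^{y^2}\rangle$ is a non-trivial normal subgroup, so it equals $G$. By Theorem B, the only other simple groups are the previously known exceptions to $(2,3)$-generation. So the hypothesis of the theorem of Vsemirnov and Nuzhin [17] holds, and that theorem gives the result. ∎
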